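\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{example}[teo]{Example}

\title[The length spectrum of periodic Finsler metrics]{Iteration of closed geodesics
and the length spectrum of periodic Finsler metrics\\ on complex projective spaces}
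\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Finsler metric on $\CP^m$, $m\ge2$, all of whose geodesics are closed has the
length spectrum and the type numbers of a Katok metric. The argument applies to every metric whose
geodesic flow returns arbitrarily $C^1$-close to the identity. If such a metric is bumpy, it has
exactly $m(m+1)$ prime closed geodesics, with the lengths of Katok's examples. We use an iteration
formula, in the spirit of Bott's, for whole sublevels of the energy. At a return time the sublevel
determines a hypergeometric function, and the lengths are read off from the primes in its
denominators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When all the geodesics of a compact manifold are closed, they have a common period \cite{Wa}, and
one wants to know which shorter lengths can occur. For simply connected Riemannian manifolds,
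Berger conjectured that all prime geodesics have the same length; see \cite{GrGr,RW,Di} for the
proofs on spheres. For Finsler metrics this is false, by Katok's examples \cite{Ka,Zi}, which are
obtained by adding a Killing field to the unit spheres of a symmetric metric. On $\CP^m$ they
depend on real numbers $h,\lambda_0,\dots,\lambda_m$. The lengths of their closed geodesics are
the positive multiples of the numbers $1/\nu_{ij}$, where
\begin{equation}\label{eq:nu}
\nu_{ij}=h+\lambda_j-\lambda_i>0,\qquad 0\le i,j\le m,\quad i\ne j.
\end{equation}
All geodesics are closed when the $\nu_{ij}$ are commensurable. The Finsler form of Berger's
problem is therefore whether a Finsler metric all of whose geodesics are closed must have the
length spectrum of a Katok metric. The same question arises for the flows with finitely many closed
orbits that are built, as in \cite{Ka}, as limits of periodic ones.

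On $S^2$ such questions can be answered by three-dimensional methods \cite{CM,CHHL}; see also
\cite{BFIMZ} for constant flag curvature. Much less is known in higher dimension. Mazzucchelli and
Radeschi \cite{MR} showed that a convex hypersurface with periodic characteristic flow resembles
an ellipsoid in several ways, but its spectrum is not identified. The comparison of
pseudo-rotations with their linear models is studied in \cite{GiGu} and, under a non resonance
hypothesis, in \cite{CGG}; note that the numbers \eqref{eq:nu} are always resonant for $m\ge2$. For
bumpy Finsler metrics satisfying an index condition, Duan, Long and Wang \cite{DLW} obtained at
least as many closed geodesics as in Katok's examples. We know of no result that determines the
lengths in dimension greater than two without a curvature assumption.

In this paper we solve the problem for every closed manifold $M$ homotopy equivalent to $\CP^m$,
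$m\ge2$. If all geodesics are closed, we show (Theorem~\ref{thm:closed}) that \emph{the set of
lengths of closed geodesics, iterates included, and the type numbers at each length are those of a
Katok metric}. This follows from a statement (Theorem~\ref{thm:main}) on \emph{recurrent} metrics,
those whose geodesic flow returns arbitrarily $C^1$-close to the identity. Sufficiently fast limits
of periodic flows have this property. A second application (Theorem~\ref{thm:bumpy}) is that
\emph{a bumpy recurrent metric has exactly $m(m+1)$ prime closed geodesics, of lengths
$1/\nu_{ij}$}. No curvature, index or non resonance condition is imposed.

Our argument has a parallel in the Fourier theorem of Bott \cite{Bo}, in the form given by Javaloyes, de
Lima and Piccione \cite{JLP}. There the second variation at an iterate $\gamma^N$ is split
according to the characters of $\Z_N$. The trivial character gives back the problem for $\gamma$.
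The pieces belong to a family of problems twisted by a complex parameter, in which the value $1$
carries a correction term. We use that theorem for bumpy metrics, while our main argument concerns a whole sublevel of the energy. For a prime $p$,
the part of the sublevel $pa$ on which $\Z_p$ acts trivially is the sublevel $a$, while the other
characters contribute only factors that are invertible at $p$. The resulting iteration formula
(Proposition~\ref{thm:iteration}) turns homological degrees at level $a$ into powers of $p$ at level
$pa$. We also twist the coefficients by a parameter $q$. At a return time $T$ of the flow, the
value $q=1$ is the only exceptional one. This forces the top homology class of the sublevel to
solve a hypergeometric equation (Proposition~\ref{thm:return}). Letting $p$ vary, we recover all the
sublevels $T/p$ from the exponents of that one equation.

Several ingredients come from elsewhere. Equivariant Morse theory for closed geodesics goes back
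to Hingston \cite{Hi}. The use of Smith theory to compare an action filtration with its iterates is
due to Seidel \cite{Se} and Shelukhin \cite{Sh}, and it is central in \cite{CGG,OA,CDZ}. That
twisted coefficients annihilate loop space homology was exploited by Ritter \cite{Ri}. The
functions of Section~\ref{sec:lattices} are the Hermite--Pad\'e approximants studied by Mahler
\cite{Ma}, and recognizing them from their singularities is Riemann's method, see \cite{BH}.

The algebraic part of the argument is isolated in Section~\ref{sec:lattices}. The iteration
formula is proved in Section~\ref{sec:homology}, and the sublevels at return times are described in
Section~\ref{sec:return}. Section~\ref{sec:geodesics} contains the results on closed geodesics. In
the last section we say what the method leaves open.

\section{On a class of lattices of exponential polynomials}\label{sec:lattices}

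\subsection{The setup}
Fix $m\ge2$. Let $z$ be a variable, and set $\partial=\mathrm d/\mathrm dz$, $q=e^z$ and
$\cR=\Z[q,q^{-1}]$. Denote by $\cE$ the space of functions
\[f=\sum_{l=0}^mA_l(q)\,\frac{z^l}{l!},\qquad A_l\in\Q[q,q^{-1}].\]
Given a prime $p$, let $\cO$ be the localization of $\cR$ at the ideal $(p)$. It is a discrete
valuation ring, with valuation $v_p$, fraction field $\Q(q)$ and residue field $\F_p(q)$. It is
preserved by $\partial$ and by $q\mapsto q^p$, and $q-1$ is one of its units.

A \emph{lattice} is the $\cO$-span of a basis of the $(m+1)$-dimensional space $\Q(q)\cE$. For
lattices $\cL\supset\cL'$ we write $[\cL:\cL']$ for the length of the quotient. We set
\[\cL^0=\sum_{l=0}^m\cO\,\frac{z^l}{l!},\qquad \cL^*=\sum_{l=0}^m\cO\,\frac{(pz)^l}{l!},\qquad
\cL(f)=\sum_{l=0}^m\cO\,\partial^lf.\]
Note that $\cL(rf)=\cL(f)$ if $r$ is a unit of $\cO$.

\subsection{Hypergeometric lattices}
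A pair $\alpha,\beta\in\Z^{m+1}$ is \emph{admissible} if $\alpha_i\le0\le\beta_j$ for all $i,j$.
For such a pair define
\begin{equation}\label{eq:g}
\psi(s)=\prod_{j=0}^m\,\prod_{l=\alpha_j}^{\beta_j}(s-l),\qquad
g_{\alpha,\beta}(z)=\sum_{l\in\Z}\Res_{s=l}\frac{e^{sz}}{\psi(s)}\in\cE,
\end{equation}
and put $\cL(\alpha,\beta)=\cL(g_{\alpha,\beta})$. The Laplace transform of $g=g_{\alpha,\beta}$ is
$1/\psi$, and $g=z^w/w!+\cdots$ with $w=\deg\psi-1$. If $P(s)=\prod(s-\alpha_i)$ and
$Q(s)=\prod(s-\beta_j)$, then
\begin{equation}\label{eq:hyper}
\frac{P(s)}{\psi(s)}=\frac{Q(s-1)}{\psi(s-1)},\qquad\text{hence}\qquad
P(\partial)g=q\,Q(\partial)g.
\end{equation}

\begin{lem}\label{thm:index}
$\cL(\alpha,\beta)$ is a lattice containing $\cL^0$, and
\[[\cL(\alpha,\beta):\cL^0]=\sum_{i,j=0}^mv_p\big((\beta_j-\alpha_i)!\big).\]
If $\beta_j>0$ and $p$ divides none of the numbers $\beta_j-\alpha_i$, $0\le i\le m$, then
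$\cL(\alpha,\beta)$ does not change when $\beta_j$ is lowered by $1$.
\end{lem}
\begin{proof}
The polynomial $R=(P-qQ)/(1-q)\in\cO[s]$ is monic, and $R(\partial)g=0$. Let $C$ be its companion
matrix. For $c\in\Z$, the generators of $\cL\big((\partial-c)g\big)$ are obtained from those of
$\cL(g)$ by the matrix $C-c$, whose determinant is $\pm R(c)$.

If $\beta_j>0$, applying $\partial-\beta_j$ to $g$ lowers $\beta_j$ by $1$, and $R(\beta_j)$ is a
unit times $\prod_i(\beta_j-\alpha_i)$. If $\alpha_i<0$, applying $\partial-\alpha_i$ raises
$\alpha_i$ by $1$, and $R(\alpha_i)$ is a unit times $\prod_j(\beta_j-\alpha_i)$. Finitely many such
steps lead to $g_{0,0}=z^m/m!$, whose lattice is $\cL^0$. All the statements follow.
\end{proof}

\begin{lem}\label{thm:cover}
If $\cL^0\subset p\,\cL(\alpha,\beta)$, then every residue class modulo $p$ contains at least
$m+1$ roots of $\psi$, counted with multiplicity.
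\end{lem}
\begin{proof}
For $f\in\cE$ with Laplace transform $\phi$, set
\[\Psi(f)=\sum_{k\in\Z}q^k\sum_{l\le k}\Res_{s=l}\ \phi(s)\,\psi(s-k)\ \in\Q((q)).\]
Multiplying $f$ by $q$ replaces $\phi(s)$ by $\phi(s-1)$, so $\Psi$ is $\cR$-linear.

Take $f=\partial^rg$ with $r\le m$, so that $\phi=s^r/\psi$. For $k<0$, all poles of
$\psi(s-k)/\psi(s)$ are greater than $k+\min\beta_j\ge k$, and the coefficient of $q^k$ is zero. For
$k\ge0$, they are all smaller than $k+\max\alpha_i\le k$. The coefficient is then the sum of all the
residues, which is an integer because $\psi$ is monic. Thus $\Psi(\partial^rg)\in\Z[[q]]$.

For $f=z^l/l!$ we have $\phi=s^{-l-1}$ and $\Psi(f)=\sum_{k\ge0}q^k\psi^{(l)}(-k)/l!$. By
hypothesis, some element of $\cR\setminus p\cR$ multiplies this series into $p\Z((q))$. Since
$\F_p((q))$ is a field, $p$ divides $\psi^{(l)}(-k)/l!$ for all $l\le m$ and $k\ge0$. So $\psi$
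vanishes modulo $p$ to order at least $m+1$ at every point of $\F_p$.
\end{proof}

\subsection{A rigidity statement}
\begin{prop}\label{thm:rigid}
Let $f\in\cE$ have $A_m\ne0$ and $f=c\,z^w/w!+\cdots$, where $c\ne0$ and $w>m$. Assume that
\begin{equation}\label{eq:ode}
(q-1)\,\partial^{m+1}f=\sum_{l=0}^mr_l(q)\,\partial^lf,\qquad r_l\in\cR.
\end{equation}
Then $f=c\,q^kg_{\alpha,\beta}$ for some $k\in\Z$ and some admissible pair with
$\sum_j(\beta_j-\alpha_j)=w-m$.
\end{prop}
\begin{proof}
Regard \eqref{eq:ode} as an equation in $q$, with $\partial=q\,\mathrm d/\mathrm dq$. Since
$A_m\ne0$, the functions $f(z+2\pi ik)$, $k\in\Z$, span a space of dimension $m+1$, which is the
space of all solutions. They have moderate growth and unipotent monodromy at $q=0$ and
$q=\infty$. By Fuchs' criterion, $r_l/(q-1)$ is holomorphic at both points, so $r_l$ is a
polynomial of degree at most one. The equation therefore reads $P(\partial)f=qQ(\partial)f$, with
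$P$ and $Q$ monic of degree $m+1$. Their roots $\alpha_i$ and $\beta_j$ are integers, because the
monodromy is unipotent.

As $w>m$, the Laplace transform $\phi$ of $f$ satisfies $P(s)\phi(s)=Q(s-1)\phi(s-1)$. Hence the
order of the pole of the rational function $\phi$ at $k\in\Z$ is
\[\#\{i:\alpha_i\le k\}-\#\{j:\beta_j<k\}.\]
This equals $m+1$ for some $k$, since $A_m\ne0$. Dividing $f$ by $q^k$, we may assume $k=0$, and then
$(\alpha,\beta)$ is admissible. By \eqref{eq:hyper}, the rational function $\phi\psi$ is periodic,
hence constant. Finally, $\phi\sim c\,s^{-w-1}$ at infinity, which gives the constant and the
degree of $\psi$.
\end{proof}

\section{On the equivariant homology of the sublevels}\label{sec:homology}

\subsection{The loop space and its cyclic cover}
From now on $M$ is a closed manifold homotopy equivalent to $\CP^m$, of dimension $n=2m\ge4$, and $F$
is a smooth Finsler metric on $M$, not necessarily reversible. Closed geodesics are oriented and
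are counted up to rotation of the parameter. Let $\Lambda M$ be the space of $H^1$-loops
$\R/\Z\to M$, with its circle action. We identify $M$ with the constant loops and set
\[\Lambda^a=\Big\{\gamma\in\Lambda M:\int_0^1F(\dot\gamma)^2\le a^2\Big\}.\]
The same superscript is used for spaces of paths. We use the standard Morse theory of the energy
\cite{Me}, including approximation by broken geodesics.

A number $a>0$ is \emph{regular} if it is not the length of a closed geodesic. In that case the
equivariant homotopy type of $\Lambda^a$ is stable under small changes of $a$ and $F$. Perturbing $F$
to a bumpy metric \cite{RT} shows that it is the type of a finite $S^1$-CW complex. In particular,
$\chi(\Lambda^a)=\chi(M)=m+1$.

Let $\Sigma\to M$ be the circle bundle whose Euler class $x$ generates $H^2(M;\Z)$, so that
$\Sigma\simeq S^{n+1}$. Then $\Lambda\Sigma\to\Lambda M$ is a principal bundle with group
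$\Lambda S^1=\Z\times S^1\times V$, where $V$ is the space of real functions of mean zero. Hence
\[\wt\Lambda=\Lambda\Sigma/(S^1\times V)\]
is the universal cover of $\Lambda M$. Its deck group is infinite cyclic and commutes with the
rotation of loops. We call its generator $q$, and we denote preimages in $\wt\Lambda$ by a tilde. For
an $\cR$-algebra $A$, $H_*(Y;A)$ means the homology of $C_*(\wt Y)\otimes_\cR A$.

The fiber of $\wt\Lambda\to M$ is the universal cover $\wt\Omega\simeq\Omega S^{n+1}$ of the based
loop space $\Omega\simeq S^1\times\Omega S^{n+1}$. Its integral cohomology is a divided power
algebra on a class of degree $n$, and $q$ acts trivially on it.

The circle bundle $\Lambda\Sigma/V\to\wt\Lambda$ is rotation equivariant. Let
$t\in H^2_{S^1}(\wt\Lambda;\Z)$ be its Euler class. The set $\wt M$ consists of copies $M_k$ of $M$,
represented by the loops that wind $k$ times around a fiber of $\Sigma$. For a suitable sign of the
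generator $u\in H^2(BS^1;\Z)$, we have
\begin{equation}\label{eq:t}
t|_{M_k}=x+ku,\qquad q^*t=t+u.
\end{equation}

\subsection{The lattice of a sublevel}
For an $S^1$-space $Y$ of finite dimensional homotopy type, put
$H^{S^1}_j(Y)=H_{j+2r}(Y\times_{S^1}S^{2r+1};\Z)$ with $r$ large. This is a module over
$H^*_{S^1}(Y)$, in which $u$ lowers degrees by two. It vanishes in high degrees, and for a point it
is $\Z[u]$. Projection to a point gives a pairing $\langle\cdot,\cdot\rangle$ of equivariant
cohomology and homology with values in $\Z[u]$. The following facts are standard; see \cite{AP} for
their cohomological form. They hold with the twisted coefficients above.

\begin{itemize}
\item[(E1)] There is a Gysin sequence
$H^{S^1}_{j+2}(Y)\xrightarrow{u}H^{S^1}_j(Y)\to H_j(Y)\to H^{S^1}_{j+1}(Y)$. Thus, if $H_*(Y;A)$ is
free over $A$ and lies in even degrees, a homogeneous basis lifts to $H^{S^1}_*(Y;A)$, and any
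lift is a basis over $A[u]$.
\item[(E2)] An orbit $S^1/\Z_k$ has equivariant homology $\Z[u]/(ku)$. Thus, for a finite complex,
every class $\xi$ has a multiple $cu^r\xi$, $c\ne0$, that comes from $Y^{S^1}$. It also has such a
multiple with $p\nmid c$ that comes from $Y^{\Z_p}$.
\item[(E3)] (Smith's inequality.) For a finite complex and a field of characteristic $p$, the total
dimension of $H_*(Y^{\Z_p})$ is at most that of $H_*(Y)$.
\end{itemize}

Let $a$ be regular. To a class $\xi\in H^{S^1}_{2j}(\wt\Lambda^a)$ we associate the series
\[f_\xi(z)=\sum_{N\ge0}\langle t^N,\xi\rangle\big|_{u=1}\,\frac{z^N}{N!}.\]
Here $\langle t^N,\xi\rangle$ is an integer multiple of $u^{N-j}$, and it is zero for $N<j$. By
\eqref{eq:t},
\[f_{u\xi}=f_\xi,\qquad f_{t\xi}=\partial f_\xi,\qquad f_{q\xi}=e^zf_\xi,\]
and the generator of $H_{2l}(M_k)$ gives $e^{kz}z^l/l!$. By (E2), every $f_\xi$ belongs to $\cE$. We
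denote by $\cL^a$ the $\cO$-span of all the $f_\xi$. It contains $\cL^0$, which is the span of the
classes coming from $\wt M$.

\subsection{An iteration formula}
Whenever $H_*(\Lambda^a;\Q(q))$ has a basis of $m+1$ elements of even degrees
$2j_0(a)\le\dots\le2j_m(a)$, we set
\[\fn(a)=\sum_{i=0}^m\big(j_i(a)-i\big).\]
Let $\ell$ be the length of a shortest closed geodesic.

\begin{prop}[Iteration formula]\label{thm:iteration}
Assume that $pa$ is regular and that $H_*(\Lambda^{pa};\F_p(q))$ has dimension $m+1$. Then:
\begin{itemize}
\item[(a)] $H_*(\Lambda^a;\cO)$ is free of rank $m+1$ and lies in even degrees.
\item[(b)] If $a<p\ell$, then $\cL^*$ has a basis $e_0,\dots,e_m$ such that the $p^{-j_i(a)}e_i$ form
a basis of $\cL^{pa}$. In particular, $\cL^{pa}$ determines the numbers $j_i(a)$, and
$[\cL^{pa}:\cL^0]=\fn(a)$.
\end{itemize}
\end{prop}
\begin{proof}
The map $\gamma\mapsto\gamma^p$ identifies $\Lambda^a$ with the fixed set $Y$ of $\Z_p$ in
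$\Lambda^{pa}$. It multiplies $\pi_1(\Lambda M)$ by $p$. So $\wt Y$ consists of $p$ copies of
$\wt\Lambda^a$, and its homology is obtained by the extension of scalars $q\mapsto q^p$. By (E3),
$H_*(\Lambda^a;\F_p(q))$ has dimension at most $m+1$. Since the Euler characteristic is $m+1$, equality
holds and all degrees are even. This gives (a).

Lift a basis to classes $\xi_i$ of degrees $2j_i=2j_i(a)$, and put $f_i=f_{\xi_i}$. If $a<p\ell$, the
fixed set of $\Z_p$ in $\Lambda^a$ deforms equivariantly onto $M$. By (E1) and (E2), the $f_i$ then
form a basis of $\cL^a=\cL^0$. Hence the functions $e_i(z)=f_i(pz)$ form a basis of $\cL^*$.

The circle acts on $Y$ through the $p$-th power of its action on $\Lambda^a$, and iteration is
compatible with the bundle that defines $t$. Restriction along the $p$-th power homomorphism
replaces $u$ by $pu$ and does not change the underlying ordinary classes. It therefore turns the
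$\xi_i$ into classes $\xi_i'$ that lift a basis of $H_*(Y;\cO)$, with
\[\langle t^N,\xi_i'\rangle=p^{N-j_i}\langle t^N,\xi_i\rangle,\qquad\text{that is,}\qquad
f_{\xi'_i}=p^{-j_i}e_i.\]
By (E1) and (E2), these functions span $\cL^{pa}$. The last assertions follow from the uniqueness
of elementary divisors and from $[\cL^0:\cL^*]=\sum i$.
\end{proof}

\subsection{Katok metrics and polynomial loops}
Scale the Fubini--Study metric of $\CP^m$ so that its prime geodesics have length $1/h$. Let
$\mathcal K$ be the Killing field that generates $\tau\mapsto\mathrm{diag}(e^{2\pi i\lambda_j\tau})$.
Its maximal norm is $(\max\lambda_j-\min\lambda_j)/h$, which is less than $1$ under
\eqref{eq:nu}. The \emph{Katok metric} $F_{h,\lambda}$ has as unit balls the Fubini--Study balls
translated by $\mathcal K$. Its geodesics are obtained by composing the Fubini--Study geodesics with
the flow of $\mathcal K$, which gives the lengths stated in the Introduction \cite{Zi}.

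\begin{example}\label{exa:loops}
Let $B\ge1$ be an integer, and let $(\alpha,\alpha+B)$ be admissible with
$\max\alpha_j-\min\alpha_j<B$. For $T>0$, consider $F_{h,\lambda}$ with $h=B/T$ and $\lambda=\alpha/T$.
Its flow has period $T$. We claim that for all small $\ep>0$ there is a class
\begin{equation}\label{eq:zeta}
\zeta\in H^{S^1}_{n(B+1)}(\wt\Lambda^{T+\ep})\qquad\text{with}\qquad
f_\zeta=\pm B!\,g_{\alpha,\alpha+B}.
\end{equation}

Let $\mathbb P$ be the projective space of the trigonometric polynomials $c:\R/\Z\to\C^{m+1}$ whose
$j$-th component has its frequencies in $[\alpha_j,\alpha_j+B]$. Its complex dimension is
$(m+1)(B+1)-1$. The Fourier coefficients of orders $1,\dots,B$ of $|c|^2/\|c\|_{L^2}^2$ define an
equivariant map from $\mathbb P$ to a representation with Euler class $\pm B!\,u^B$. Its zero set $Z$
consists of the $[c]$ with $|c|$ constant. Capping $[\mathbb P]$ with the pull-back of the Thom
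class gives a class of degree $n(B+1)$ in any invariant neighborhood $U$ of $Z$. Its image in
$\mathbb P$ is $\pm B!\,u^B[\mathbb P]$.

For small $U$, the rule $[c]\mapsto c/|c|$ defines an equivariant map $U\to\wt\Lambda$. If
$|c|\equiv1$, write $c=\mathrm{diag}(e^{2\pi i\alpha_j\tau})c_0$. By Bernstein's inequality, the
derivative of $e^{-\pi iB\tau}c_0$ has norm at most $\pi B$. So $[c_0]$ has speed at most $B/h=T$ in
the scaled Fubini--Study metric, and $[c]$ has $F_{h,\lambda}$-speed at most $T$. Hence a small $U$
is mapped into $\wt\Lambda^{T+\ep}$, and we let $\zeta$ be the image of the above class. The pull-back
of $t$ extends to the tautological class of $\mathbb P$, whose relation at $u=1$ is $\psi(t)=0$.
Thus $\langle t^N,[\mathbb P]\rangle|_{u=1}$ is, up to a fixed sign, the sum of the residues of
$s^N/\psi(s)$. This proves \eqref{eq:zeta}.
\end{example}

\begin{lem}\label{thm:omega}
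There is $\omega\in H^n_{S^1}(\wt\Lambda;\Z)$ with $t^{m+1}=u\,\omega$, and it restricts to a
generator of $H^n(\wt\Omega;\Z)$.
\end{lem}
\begin{proof}
Since $x^{m+1}=0$, the class $\omega$ exists by the Gysin sequence. We may take $M=\CP^m$.
Example~\ref{exa:loops} with $B=1$ and $\alpha=0$ gives $\langle t^{2m+1},\zeta\rangle=\pm u$. So the
ordinary class $x^m\omega$ takes the value $\pm1$ on a cycle. The spectral sequence of
$\wt\Lambda\to M$ collapses, so $H^n(\wt\Lambda;\Z)$ has a basis $x^m,\omega_0$, where $\omega_0$
restricts to a generator. If $\omega=c\,\omega_0+c'x^m$, then $x^m\omega=c\,x^m\omega_0$, whence
$c=\pm1$.
\end{proof}

\section{On the return times}\label{sec:return}

\begin{defin}
Let $\varphi$ be the geodesic flow on the unit sphere bundle $SM$. A \emph{return sequence} is a
sequence $T_k\to\infty$ such that $\varphi^{T_k}\to\mathrm{id}$ in the $C^1$-topology. The metric is
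\emph{recurrent} if it has a return sequence.
\end{defin}

In this section $\ep>0$ is any sufficiently small number, and $T=T_k$ with $k$ sufficiently large in
terms of $\ep$.

\subsection{Based loops}
\begin{lem}\label{thm:based}
No geodesic loop has length $T\pm\ep$. There is an integer $B\ge1$, bounded by a constant times
$T$, such that:
\begin{itemize}
\item[(a)] $H_j(\wt\Omega^{T+\ep})\to H_j(\wt\Omega)$ is an isomorphism for $j<nB$ and is onto for
$j=nB$. Moreover, $H_{nB}(\wt\Omega^{T+\ep})\cong\cR$, and the higher groups vanish.
\item[(b)] $H_*(\Omega^{T-\ep};\Q(q))$ is one-dimensional, in degree $n(B-1)$.
\end{itemize}
\end{lem}
\begin{proof}
For $|\sigma|\le\ep$, the map $\varphi^{T+\sigma}$ is $C^1$-close to $\varphi^\sigma$. This gives the
first assertion. It also shows that $T\pm\ep$ is not conjugate to $0$ along any geodesic, and that
there are exactly $n-1$ conjugate instants in between, counted with multiplicity. Indeed, that
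number is a Maslov index, and so it is stable under perturbation. By continuity, the number $D$ of
conjugate instants in $\left]0,T+\ep\right[$ is the same for all geodesics. By Sturm comparison,
$D=O(T)$.

Let $o$ be the base point, and let $\Omega_y$ be the space of paths from $o$ to $y$. Call
\emph{front of radius $a$} the set of endpoints of the geodesics of length $a$ issuing from $o$. Off
this front, the pairs $(\Omega_y,\Omega_y^a)$ form a fibration up to homotopy, by Ehresmann's
theorem in the broken geodesic model. The fronts of radii $T\pm\ep$ are small embedded spheres
around $o$, being $C^1$-close to the forward and backward spheres of radius $\ep$.

Choose $y$ far from $o$ and conjugate to it along no geodesic, and put $\Omega'=\Omega_y^T$. No
geodesic from $o$ to $y$ has its length in $[T-\ep,T+\ep]$. By the index theorem, $\Omega'$ has cells of
dimension at most $D-n+1\le D-3$, and $\Omega_y\simeq\Omega$ is obtained from it by attaching cells
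of dimension at least $D$. So $H_j(\Omega')\cong H_j(\Omega)$ for $j<D$, with any coefficients. In
particular, $H_j(\Omega;\Z)=0$ for $D-n+1<j<D$. This group is non zero whenever $j\equiv0,1$ modulo
$n$, and therefore $D=nB$ for some $B\ge1$. We also get $H_*(\Omega';\Q(q))=0$.

Now move $y$ to $o$ along an arc that crosses each of the two spheres once, transversally. At the
front of radius $T+\ep$, which expands, one nondegenerate geodesic of index $D$ enters the sublevel.
At the front of radius $T-\ep$, which contracts, one of index $D-n+1$ leaves it. Hence
\[\Omega^{T+\ep}\simeq\Omega'\cup e^D,\qquad \Omega'\simeq\Omega^{T-\ep}\cup e^{D-n+1}.\]
This proves everything except the surjectivity in degree $D$. Since
$H_D(\wt\Omega)\cong H_D(\Omega)$, it suffices to check that with ordinary integer coefficients.

Let $\cP$ be the space of all paths issuing from $o$. For $W\subset M$, let $\cP_W$ consist of
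those that end in $W$, and put $G(W)=H_D(\cP_W,\cP_W^T)$. Let $U$ be a small ball around $o$, from whose
points $o$ is reached by segments shorter than $\ep$. The front of radius $T$ lies in a smaller
closed ball, whose complement we call $W$. Both $\cP$ and $\cP^T$ are contractible, so the
Mayer--Vietoris sequence gives $G(U\cap W)\cong G(U)\oplus G(W)$. Over the simply connected sets $W$
and $U\cap W$ we have fibrations whose fiber $(\Omega_y,\Omega')$ has no homology below degree $D$. So
$G(U\cap W)\to G(W)$ is an isomorphism, and $G(U)=0$. Appending the segments gives a map
$(\cP_U,\cP_U^T)\to(\Omega,\Omega^{T+\ep})$, which is a homotopy equivalence on $\cP_U$. Thus
$H_D(\Omega)\to H_D(\Omega,\Omega^{T+\ep})$ factors through $G(U)=0$, as required.
\end{proof}

\subsection{The lattice at a return time}
\begin{prop}\label{thm:return}
With $B$ as in Lemma~\ref{thm:based}, the following hold.
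\begin{itemize}
\item[(a)] $H_*(\Lambda^{T+\ep};\F_p(q))$ has dimension $m+1$ for every $p$. The numbers
$\fn(T\pm\ep)$ are defined, and $\fn(T+\ep)-\fn(T-\ep)=m(m+1)$.
\item[(b)] There is an admissible pair with $\sum_j(\beta_j-\alpha_j)=(m+1)B$ such that, for every
prime $p$,
\[\cL^{T+\ep}=B!\,\cL(\alpha,\beta).\]
\item[(c)] For the metric of Example~\ref{exa:loops}, with the numbers $T$, $B$, $\alpha$ of that
example, $\cL^{T+\ep}=B!\,\cL(\alpha,\alpha+B)$.
\end{itemize}
\end{prop}
\begin{proof}
As no geodesic loop has length $T\pm\ep$, the evaluation maps $\Lambda^{T\pm\ep}\to M$ are fibrations up
to homotopy, with fibers $\Omega^{T\pm\ep}$. By Lemma~\ref{thm:based}, the relevant spectral sequences
lie in even degrees and collapse. We obtain $j_i(T+\ep)=mB+i$ and $j_i(T-\ep)=m(B-1)+i$, and (a)
follows.

The top group $H_{n(B+1)}(\wt\Lambda^{T+\ep})$ is isomorphic to $\cR$. Let $\bar\xi$ be a generator,
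let $\xi$ be its equivariant lift, and put $f=f_\xi$. The classes $x^l\bar\xi$, $0\le l\le m$, span a
free $\cR$-submodule of $H_*(\wt\Lambda^{T+\ep})$. The quotient has a filtration with graded module
$H_*(M)\otimes H_{<nB}(\wt\Omega)$. So the quotient is killed by a power of $q-1$, it vanishes above
degree $nB$, and in degree $nB$ it is killed by $q-1$.

Since $q-1$ is a unit of $\cO$, (E1) gives $\cL^{T+\ep}=\cL(f)$. This contains $\cL^0$, so
$A_m\ne0$. The class $\omega\xi$ has degree $nB$. By the Gysin sequence, $(q-1)\omega\xi$ is then an
$\cR[u]$-combination of the $t^l\xi$, $l\le m$. As $t^{m+1}\xi=u\,\omega\xi$, the function $f$ satisfies
an equation \eqref{eq:ode}.

Put $w=(m+1)B+m$. For $N=(m+1)b+l$ with $0\le l\le m$, we have
$\langle t^N,\xi\rangle=u^b\langle t^l\omega^b,\xi\rangle$. If $N<w$, this vanishes for reasons of
degree. For $N=w$ it equals $u^B\langle x^m\omega^B,\bar\xi\rangle$. By Lemma~\ref{thm:omega},
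$\omega^B$ restricts to $B!$ times a generator of $H^{nB}(\wt\Omega)$. By the surjectivity in
Lemma~\ref{thm:based}(a), the value is therefore $\pm B!\,u^B$. Hence $f=\pm B!\,z^w/w!+\cdots$, and
Proposition~\ref{thm:rigid} gives (b).

In case (c) we have $\varphi^T=\mathrm{id}$, so the preceding arguments apply to $T$. The conjugate
instants are those of the Fubini--Study metric, so the two meanings of $B$ agree. The class $\zeta$
of \eqref{eq:zeta} has top degree, hence $\zeta=r\xi$ with $r\in\cR$. Comparing the coefficients of
$z^w$ gives $r(1)=\pm1$. So $r$ is a unit of $\cO$, and $\cL(f)=\cL(f_\zeta)$.
\end{proof}

\section{Closed geodesics of recurrent Finsler metrics}\label{sec:geodesics}

\subsection{Comparison with a Katok metric}
\begin{teo}\label{thm:main}
Let $F$ be a recurrent Finsler metric on a closed manifold homotopy equivalent to $\CP^m$, $m\ge2$.
There is a Katok metric $F_0=F_{h,\lambda}$ such that the following hold whenever $a<b$ are regular
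for both metrics.
\begin{enumerate}
\item $H_*(\Lambda^a;\Q(q))$ has dimension $m+1$ and lies in even degrees $2j_i(a)$, which are the
same for $F$ and $F_0$.
\item $\fn(a)=\sum_{i\ne j}\lfloor a\,\nu_{ij}\rfloor$, with $\nu_{ij}$ as in \eqref{eq:nu}.
\item $H_*(\Lambda^b/S^1,\Lambda^a/S^1;\Q(q))$ lies in odd degrees and has dimension
$\fn(b)-\fn(a)$. Its Betti numbers are the same for $F$ and $F_0$.
\end{enumerate}
\end{teo}
\begin{proof}
Fix a return sequence $T_k$ and a small $\ep$. Proposition~\ref{thm:return} gives $B_k$, $\alpha^k$
and $\beta^k$, all of size $O(T_k)$. After passing to a subsequence,
\[B_k/T_k\to h,\qquad \alpha^k/T_k\to\lambda,\qquad \beta^k/T_k\to\kappa,\qquad
\sum_j(\kappa_j-\lambda_j)=(m+1)h.\]
For the moment, put $\nu_{ij}=\kappa_j-\lambda_i\ge0$ for all $i$ and $j$.

\smallskip\noindent\emph{Step 1: the function $\fn$.}
Let $a$ be regular for $F$. By the prime number theorem, there are primes $p_k$ with
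$a_k=(T_k+\ep)/p_k\to a$. For large $k$, $\Lambda^{a_k}$ is equivalent to $\Lambda^a$, and
Proposition~\ref{thm:iteration} applies to $a_k$ and $p_k$. So the $j_i(a)$ are defined. By
Lemma~\ref{thm:index} and Proposition~\ref{thm:return}(b),
\[\fn(a)=\sum_{i,j}v_{p_k}\big((\beta^k_j-\alpha^k_i)!\big)-(m+1)\,v_{p_k}(B_k!).\]
Now $v_p(N!)=\lfloor N/p\rfloor$ for $N<p^2$. Hence, if none of the numbers $a\nu_{ij}$ and $ah$ is a
positive integer,
\begin{equation}\label{eq:count}
\fn(a)=\sum_{i,j}\lfloor a\nu_{ij}\rfloor-(m+1)\lfloor ah\rfloor.
\end{equation}
By Proposition~\ref{thm:return}(a), $\fn$ does not vanish identically, so $h>0$.

\smallskip\noindent\emph{Step 2: all the $\nu_{ij}$ are positive.}
Take $\delta>0$ small, with $2\delta h<1$ and $2\delta\nu_{ij}<1$ for all $i,j$. By Dirichlet's
theorem, there are bounded positive integers $N_k$ such that $hN_kT_k$ is within $h\delta/2$ of an
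integer. The numbers $N_kT_k$ again form a return sequence. Apply
Proposition~\ref{thm:return}(a) to it, with $\delta$ in place of $\ep$, and evaluate \eqref{eq:count}
at suitable points close to $N_kT_k\pm\delta$. This gives
\[m(m+1)\le\#\{(i,j):\nu_{ij}>0\}-(m+1).\]
So all the $(m+1)^2$ numbers $\nu_{ij}$ are positive.

\smallskip\noindent\emph{Step 3: the parameters are those of a Katok metric.}
Now take primes $p\le B_k$ with $p/B_k\to1$. We have
\[\cL^0\subset\cL^{T_k+\ep}=B_k!\,\cL(\alpha^k,\beta^k)\subset p\,\cL(\alpha^k,\beta^k).\]
By Lemma~\ref{thm:cover}, the intervals of integers $[\alpha^k_j,\beta^k_j]$ together cover $\Z/p\Z$
at least $m+1$ times. In the limit, the intervals $[\lambda_j,\kappa_j]$ cover almost every point of
$\R/h\Z$ at least $m+1$ times. Their total length is $(m+1)h$, so the multiplicity is constant almost
everywhere. Thus the left endpoints and the right endpoints form the same multiset modulo $h$.

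Renumber the $\beta_j^k$ and the $\kappa_j$, which does not affect $\psi$, so that
$\kappa_j-\lambda_j\in h\Z$ for all $j$. These $m+1$ differences are positive by Step~2, and their sum
is $(m+1)h$. So $\kappa_j=\lambda_j+h$. Therefore \eqref{eq:nu} holds, the metric $F_0=F_{h,\lambda}$ is
defined, and \eqref{eq:count} becomes (2), both sides being locally constant.

\smallskip\noindent\emph{Step 4: the degrees.}
Let $a$ be regular for $F$ and $F_0$. We may assume that $ah\notin\Z$. Take $p_k$ as in Step~1, and
move $\beta^k$ to $\alpha^k+B_k$ by unit steps. For large $k$, all the intermediate pairs are admissible.
Their differences $\beta_j-\alpha_i$ equal $p_k(a\nu_{ij}+o(1))$, so they are prime to $p_k$. By
Lemma~\ref{thm:index}, at the prime $p_k$ we have
\[\cL^{T_k+\ep}=B_k!\,\cL(\alpha^k,\alpha^k+B_k).\]
By Proposition~\ref{thm:return}(c), this is also the lattice just above the level $T_k$ for the Katok
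metric $F_k$ with parameters $B_k/T_k$ and $\alpha^k/T_k$. These metrics converge to $F_0$. So for large
$k$, their sublevels near $a$ are equivalent to that of $F_0$. Applying
Proposition~\ref{thm:iteration} to both $F$ and $F_k$ proves (1).

\smallskip\noindent\emph{Step 5: the relative groups.}
By (E1), $H^{S^1}_*(\Lambda^a;\Q(q))$ is free over $\Q(q)[u]$, on generators of degrees $2j_i(a)$. By
(E2), it maps injectively to $H^{S^1}_*(\Lambda^b;\Q(q))$. The relative group is the cokernel. It lies in
even degrees, its Betti numbers are determined by the $j_i(a)$ and $j_i(b)$, and its dimension is
$\fn(b)-\fn(a)$. The action is locally free outside $M$, so the relative group in degree $j$ is
$H_{j-1}(\Lambda^b/S^1,\Lambda^a/S^1;\Q(q))$. This proves (3).
\end{proof}

If $L$ is an isolated length, we call \emph{type numbers} at $L$ the Betti numbers in (3), for
$a<L<b$ close to $L$. They are the usual rational type numbers whenever the cover $\wt\Lambda$ is
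trivial over the critical set. That is always so over a single orbit, since the action lifts. It is
also so when the flow is periodic, because a suitable iteration maps the critical set into a copy
of $SM$, and $H_1(SM;\Z)=0$.

\subsection{Metrics all of whose geodesics are closed}
\begin{teo}\label{thm:closed}
Let $F$ be a Finsler metric on a closed manifold homotopy equivalent to $\CP^m$, $m\ge2$, all of
whose geodesics are closed. Then $F$ has the length spectrum and the type numbers of a Katok metric
$F_{h,\lambda}$. Explicitly, $L>0$ is the length of a closed geodesic if and only if
$L\nu_{ij}\in\Z$ for some $i\ne j$, and the number of such pairs $(i,j)$ is the sum of the type numbers
at $L$.
\end{teo}
\begin{proof}
Wadsley's theorem \cite{Wa} says that a geodesible flow with closed orbits on a compact connected
manifold is periodic. It applies to Reeb flows, so $\varphi^T=\mathrm{id}$ for some $T>0$, and $F$ is
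recurrent. The critical sets of the energy are fixed sets of maps of finite order, hence
nondegenerate critical manifolds. Theorem~\ref{thm:main} gives the type numbers, and it shows that
every length of $F_0$ is a length of $F$.

Conversely, let $L$ be a length of $F$. Dividing it by a power of $2$, we may assume that $L/2$ is not
a length. The numbers $(kT+\ep)/2^r$ are dense in $\left]0,\infty\right[$. So repeated use of
Proposition~\ref{thm:iteration}(a) with $p=2$ shows that, for every regular $a$, $H_*(\Lambda^a;\F_2(q))$
has a basis in the degrees $2j_i(a)$.

Take $a<L<b$ close to $L$. The group $H^{S^1}_*(\Lambda^b,\Lambda^a;\F_2(q))$ is non zero, by the Thom
isomorphism and the triviality of the cover over the critical manifold. It is killed by a power of
$u$, because the isotropy groups of that manifold have odd order. As in Step~5, it is then the
cokernel of an injective map of free modules, and its dimension is $\fn(b)-\fn(a)$. So $\fn$ jumps at
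$L$, which means that $L\nu_{ij}\in\Z$ for some $i\ne j$.
\end{proof}

\begin{example}
In a standard stationary spacetime $\R\times M$, the light rays project to the geodesics of a Finsler
metric, the Fermat metric, whose length is the elapsed time \cite{CJM}. Suppose that $M$ is homotopy
equivalent to $\CP^m$ and that all light rays are spatially periodic. By Theorem~\ref{thm:closed},
their periods are those of the static product $\R\times\CP^m$ seen from a uniformly rotating frame.
\end{example}

\subsection{Bumpy metrics}
The Jacobi equation along a closed Finsler geodesic $\gamma$ is a Morse--Sturm system, so the Fourier
theorem applies \cite{Bo,JLP}. It says that the index of the $N$-th iterate is
\begin{equation}\label{eq:bott}
\mu(\gamma^N)=\sum_{\rho^N=1}\Lambda_\gamma(\rho),
\end{equation}
where $\Lambda_\gamma(\rho)=\Lambda_\gamma(\bar\rho)$ is the multiplicity of the character $\rho$ of $\Z_N$
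in the complexified negative space. The index function $\Lambda_\gamma$ is defined on the unit circle,
and it is locally constant off the spectrum of the linearized Poincar\'e map $\mathfrak P_\gamma$. At a
semisimple eigenvalue, its jump has the parity of the multiplicity.

\begin{teo}\label{thm:bumpy}
In the situation of Theorem~\ref{thm:main}, assume that all closed geodesics of $F$ are nondegenerate.
\begin{enumerate}
\item $F$ has exactly $m(m+1)$ prime closed geodesics, and their lengths are the numbers
$1/\nu_{ij}$, $i\ne j$.
\item The number of closed geodesics of length $L$ and index $j$ is the $j$-th type number of $F_0$
at $L$.
\item If $F_0$ is bumpy and the $\nu_{ij}$ are pairwise incommensurable, then prime geodesics of $F$
and $F_0$ of equal length have the same index function, away from its jumps.
\end{enumerate}
\end{teo}
\begin{proof}
Let $\gamma$ be prime. The iterate $\gamma^N$ contributes $1$ to the type number in degree
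$\mu(\gamma^N)$ if $\Z_N$ preserves the orientation of its negative space, and nothing otherwise. The
orientation is preserved when $N$ is odd or $\Lambda_\gamma(-1)$ is even. In particular $\gamma$ itself
contributes, so $\Lambda_\gamma(1)$ is odd by Theorem~\ref{thm:main}(3).

By recurrence, some sequence of positive powers of $\mathfrak P_\gamma$ tends to the identity. So
$\mathfrak P_\gamma$ is semisimple, with spectrum on the unit circle. No eigenvalue is a root of unity,
hence exactly $n-1$ of them lie on the open upper half circle. Since $n-1$ is odd,
$\Lambda_\gamma(-1)$ is even. Thus all iterates contribute, which proves (2). If $\ell_\gamma$ is the
length of $\gamma$, it follows that
\[\sum_{\gamma\ \text{prime}}\lfloor a/\ell_\gamma\rfloor=\sum_{i\ne j}\lfloor a\nu_{ij}\rfloor
\qquad\text{for almost all }a>0.\]
Comparing the first jumps of the two sides, removing the corresponding terms and repeating, we get
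(1).

For (3), let $d$ be the difference of the two index functions. By (2) and \eqref{eq:bott},
$\sum_{\rho^N=1}d(\rho)=0$ for all $N$. So $d$ has mean zero. Let $d_\theta$ be its jump at
$e^{2\pi i\theta}$. The jumps occur at irrational $\theta$, and $d_{-\theta}=-d_\theta$. The identity
becomes $\sum_\theta d_\theta\big(\{N\theta\}-\frac12\big)=0$, where $\{\cdot\}$ is the fractional part.
Averaging it over $N$ against $e^{-2\pi iN\theta_0}$ gives
\[\sum_{(k,\theta):\ k\theta\equiv\theta_0\bmod1}d_\theta/k=0.\]
If $d$ had jumps, we could choose one, $\theta_0$, that is not of the form $k\theta$ with $|k|\ge2$ and
$\theta$ a jump; indeed, irrational numbers admit no cycle of such relations. The sum would then be
$2d_{\theta_0}\ne0$. So $d$ has no jumps, and it vanishes.
\end{proof}

\section{Final remarks and open questions}

The proof depends on the infinite cyclic cover of the loop space, and hence on $\pi_2(M)=\Z$. It says
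nothing about spheres of dimension at least three, quaternionic projective spaces or the Cayley
plane. For those, the Finsler form of Berger's problem needs a substitute for the parameter $q$.

Theorem~\ref{thm:closed} determines the lengths of closed geodesics with iterates included. It does
not decide whether a multiple of a shorter length is also the length of a prime geodesic. Nor do we
claim that the flow is conjugate to a Katok flow. Both questions call for more information on the
connected components of the critical manifolds.

Recurrence enters the proof of Theorem~\ref{thm:main} only through Lemma~\ref{thm:based}. We
conjecture that the conclusions of Theorem~\ref{thm:bumpy} hold for every bumpy Finsler metric on
$\CP^m$ with finitely many prime closed geodesics. We also expect Theorem~\ref{thm:main} to extend to
recurrent Reeb flows on the unit cotangent bundle, given an integral localization theorem in Floer
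theory.

\end{document}
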